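# Matroid Intersection with $n^{3/2+o(1)}$ Independence Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that finds a maximum common independent set of two matroids on $n$ elements with $n^{3/2+o(1)}$ independence queries in expectation. The best previous bound was $\tilde O(n^{7/4})$ (Blikstad, 2021). The exponent $3/2$ was known only for the stronger rank oracle. The algorithm has two new components. The first finds the strongly connected components of the exchange graph with $\tilde O(n)$ queries. The second reaches additive error $\varepsilon n$ with $n^{o(1)}/\varepsilon$ runs of the greedy algorithm, where earlier methods used $O(1/\varepsilon^2)$.

## 1. Introduction

Aprile and Ronco [1] compute the connected components of a matroid with $O(n\log n)$ independence queries, by exploring its fundamental graph without constructing it. The directed version of this task is the basic step of *matroid intersection*. There we are given matroids $M_1,M_2$ on a set $E$ of size $n$, and we seek a common independent set of maximum size $r$.

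### Previous results

| Source | Independence queries |
|---|---|
| Cunningham [2] | $O(nr^{3/2})$ |
| Chakrabarty, Lee, Sidford, Singla, Wong [3]; Nguyễn [4] | $\tilde O(nr)$ |
| Blikstad, van den Brand, Mukhopadhyay, Nanongkai [5] | $\tilde O(n^{9/5})$, randomized |
| Blikstad [6] | $\tilde O(nr^{3/4})$, randomized |

The last bound is the state of the art (see [7]). With a rank oracle, $\tilde O(n\sqrt r)$ queries suffice [3].

Two subproblems account for this gap:

- One augmenting path costs $\tilde O(n)$ rank queries, but the best bound with independence queries was $\tilde O(n\sqrt r)$ [5].
- A $(1-\varepsilon)$-approximation costs $\tilde O(n/\varepsilon)$ rank queries [3]. For $r=\Theta(n)$, the best bounds with independence queries were $\tilde O(n/\varepsilon^2)$ [8, 9] and $\tilde O(n^{3/2}/\varepsilon)$ [6].

### New results

Call a quantity *small* if it is at most $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$. A *greedy call* computes the greedy base of $M_1$ or $M_2$ for a given ordering of $E$. It costs $n$ independence queries.

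**Theorem 1.** A Las Vegas algorithm finds a maximum common independent set with $n^{3/2}\,2^{O(\sqrt{\log n\log\log n})}$ expected independence queries, in expected polynomial time.

**Theorem 2.** Given a common independent set $I$, a Las Vegas algorithm with $O(n\log^7 n)$ expected independence queries computes the strongly connected components of its exchange graph in topological order. It also finds a larger common independent set or concludes that $I$ is maximum.

**Theorem 3.** For $1/n\le\varepsilon\le1$, a deterministic polynomial-time algorithm finds a common independent set of size at least $r-\varepsilon n$ with $\varepsilon^{-1}2^{O(\sqrt{\log n\log\log n})}$ greedy calls.

Theorem 1 follows by applying Theorem 3 with $\varepsilon=n^{-1/2}$ and then Theorem 2 at most $\sqrt n+1$ times. It matches the rank-oracle bound up to a factor $n^{o(1)}$ when $r=n^{1-o(1)}$. We also improve the exponent of $r$ in [6] for smaller $r$, and the parallel bound of $O(n^{2/3})$ rounds in [8].

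**Corollary 4.** Matroid intersection can be solved (a) with $\tilde O(nr^{2/3})$ expected independence queries, and (b) deterministically in $n^{1/2+o(1)}$ rounds of polynomially many rank queries.

*Proof.* (a) Huang and Kobayashi [9] compute a $(1-\varepsilon)$-approximation with $O(n\varepsilon^{-2}\log r)$ independence queries. Estimate $r$ within a factor 2 by a maximal common independent set, take $\varepsilon=\Theta(r^{-1/3})$, and finish with Theorem 2.

(b) A greedy call is one round of rank queries, on the prefixes of the ordering. The whole exchange graph can also be built in one round. Use Theorem 3 with $\varepsilon=n^{-1/2}$ and then augment. ∎

### Outline and notation

Section 2 proves Theorem 2. Sections 3–5 prove Theorem 3 by a subgradient method on the prices of the elements. We show that submodularity forces each subgradient to be, essentially, a flow between elements with similar price histories (Section 4). Against such flows, an online learner can achieve regret $n^{1+o(1)}$ over $T$ rounds, instead of the usual $n\sqrt T$ (Section 3). This gives a fractional solution. Section 5 rounds it with polylogarithmically many further runs of the same method.

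Throughout, $n$ exceeds a suitable constant. For $p\in\mathbb R^E$ write $p(u,v)=p(u)-p(v)$, and let $Q=[-1,1]^E$.

## 2. Augmenting paths with near-linearly many queries

The *exchange graph* $G$ of $I$ has vertex set $E$. For $u\in I$ and $v\notin I$, it has an arc $u\to v$ if $I-u+v$ is independent in $M_1$, and an arc $v\to u$ if $I-u+v$ is independent in $M_2$. An element $v\notin I$ is a *source* if $I+v$ is independent in $M_1$, and a *sink* if $I+v$ is independent in $M_2$.

We use the classical augmentation theorem (see [5, Section 2]). If no source reaches a sink, then $I$ is maximum. If $P$ is a path from a source to a sink with no other source, no other sink and no forward chord, then $I\triangle P$ is a common independent set of size $|I|+1$.

For $v\notin I$ and nonempty $U\subseteq I$, testing $I-U+v$ in $M_1$ (or $M_2$) tells us whether $v$ has an in-neighbor (or out-neighbor) in $U$. Binary search then finds the first such neighbor in any given order [3, 4].

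**Relaxation.** Given $A,B\subseteq E$ and labels on $A$, we can find for every vertex of $B$ its in-neighbor in $A$ of least label, if one exists, with $O((|A|+|B|)\log n)$ queries. For vertices of $B\setminus I$, use binary search. For $B\cap I$, go through $A\setminus I$ by increasing label, and list the out-neighbors in $B\cap I$ that have not been listed before.

A *layout* is an ordered partition of $E$ into *cells*, such that any two vertices of a cell reach each other along arcs of $G$ that we have already found. Contract each cell to a node. An arc between different cells has length 0 if it goes forward in the order, and length 1 if it goes backward.

**Lemma 5.** Consider the graph induced by a set of labeled cells containing $N$ vertices in total. With $O((R+1)N\log^2n)$ queries we can find the least label in the radius-$R$ in-ball of every cell, together with a witnessing walk. The same holds for out-balls.

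*Proof.* For $R=0$, recurse on the first half of the cells, relax from the first half to the second, and recurse on the second half. This costs $O(N\log^2n)$ queries. To increase $R$ by one, relax all arcs once and repeat this procedure. Out-balls are symmetric. ∎

The next lemma is a directed low-diameter decomposition in the sense of [10]. Its counting step follows Fineman [11], and a related bootstrapping appears in [12].

**Lemma 6.** With $O(n\log^6n)$ queries we can turn a layout into a random layout with no new backward arcs, in which each backward arc remains backward with probability at most $1/2$.

*Proof.* Let $J=\lceil\log_{4/3}(8n)\rceil$ and $R_0=\lceil8J\ln n\rceil$. We keep an ordered list of *groups* of cells, starting with one *active* group containing all cells. For $j=1,\dots,J$, do the following.

1. Choose $R$ uniformly from $\{(J-j)R_0+1,\dots,(J-j+1)R_0\}$. Label the cells by a uniformly random permutation.
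2. Within each active group, compute for each cell $Y$ the least label $\lambda^-(Y)$ in its radius-$R$ in-ball and the least label $\lambda^+(Y)$ in its radius-$R$ out-ball.
3. Split each active group by the value of $(-\lambda^-,\lambda^+)$, and order the pieces lexicographically. Pieces with $\lambda^-=\lambda^+$ become inactive.

All cells of an inactive group reach, and are reached from, one common cell. At the end, merge each inactive group into a single cell, and keep the old cells and their old order inside each active group. The result is a layout. By Lemma 5, the cost is $O(J\cdot JR_0\cdot n\log^2n)$.

Consider an arc $Y\to Z$ inside an active group. Step 3 puts $Z$ before $Y$ only if $\lambda^-(Z)>\lambda^-(Y)$ or $\lambda^+(Y)>\lambda^+(Z)$. Both are impossible if the arc has length 0, so no new backward arcs appear.

Suppose the arc has length 1, and let $b_R$ be the size of the radius-$R$ in-ball of $Y$. The event $\lambda^-(Z)>\lambda^-(Y)$ requires the least label in this ball to lie at distance exactly $R$. Its probability is at most
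$$\mathbb E_R[1-b_{R-1}/b_R]\le\mathbb E_R\ln(b_R/b_{R-1})\le(\ln n)/R_0 .$$
The other event is symmetric. Over all $J$ levels, the total probability is at most $1/4$.

It remains to show that a fixed cell $Z$ ends in an active group with probability at most $1/4$. At a level where $Z$ is active, let $A$ and $B$ be its in-ball and out-ball. Write $X\Rightarrow Y$ if the distance from $X$ to $Y$ is at most $R$. Let $A'\subseteq A$ and $B'\subseteq B$ consist of the cells that remain in an active group with $Z$. Since the radii decrease, these sets contain the balls of $Z$ at the next level.

Let $X$ be the cell of least label in $A\cup B$, and suppose $X\in A$. If also $X\in B$, then $A'=\emptyset$. Otherwise $\lambda^-(Z)$ is the label of $X$ and $\lambda^+(Z)$ is larger. Then every $Y\in A'$ satisfies $X\Rightarrow Y$ and $Y\not\Rightarrow X$. At most $|A|^2/2$ ordered pairs in $A$ have this property. The same argument applies to $B$. As $X$ is uniform in $A\cup B$,
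$$\mathbb E\big[|A|+|B|-|A'|-|B'|\big]\ge\frac{|A|^2+|B|^2}{2|A\cup B|}\ge\frac{|A|+|B|}{4}.$$
So $Z$ stays active with probability at most $2n(3/4)^J\le1/4$. ∎

**Proof of Theorem 2.** Start with singleton cells and apply Lemma 6 until there is no backward arc. This condition can be tested with $2n$ queries, and the expected number of applications is $O(\log n)$. The cells are then the strongly connected components in topological order.

Lemma 5 with $R=0$ now finds a source–sink path if one exists. Trim it so that it has no other source or sink. One relaxation gives each vertex its earliest in-neighbor on the path. Following these in-neighbors back from the sink gives a path without forward chords. ∎

## 3. An online learner

Fix a horizon $T\le n^2$, and put
$$K=\big\lceil2^{\sqrt{\log n\log\log n}}\big\rceil,\qquad L=\lceil\log_K(2n^2)\rceil,\qquad m=KL.$$
Then $K$, $m$ and $(\log n)^{O(L)}$ are small. For integers $a\le t$, define the *checkpoints*
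$$S_j(a,t)=\{s\in[a,t]:\ K^i\mid s-a\text{ and }t-s<K^{i+1}\text{ for some }0\le i<j\}.$$
Let $\mathbb E_a$ denote the average over $a\in\{-T,\dots,-1\}$. For such $a$ and $0\le t<T$,
$$|S_L(a,t)|\le m,\qquad a\in S_L(a,t),\qquad \Pr_a[t-d\in S_L(a,t)]\le\frac{2K}d\quad(1\le d\le2T).\tag{1}$$
For the last bound, take the least $i$ with $K^{i+1}>d$. The event requires $K^i\mid t-d-a$, which has probability at most $K^{-i}+1/T\le2K/d$.

In rounds $t=0,\dots,T-1$, a learner chooses $p_t\in Q$ and then receives a vector $g_t\in[-2,2]^E$ whose coordinates sum to zero. Set $p_s=0$ for $s<0$, and define
$$d_{a,t}(u,v)=\max_{s\in S_L(a,t)}|p_s(u,v)|,$$
$$N_{a,t}=\max\{\langle g_t,f\rangle:\ |f(u,v)|\le d_{a,t}(u,v)\text{ for all }u,v\}.$$
Thus $N_{a,t}$ is the cost of transporting $g_t$ in the pseudometric $d_{a,t}$.

**Proposition 7.** For $n^{-O(1)}\le\eta\le1$, there are a small $\Gamma_0$ and a deterministic polynomial-time learner such that, for all $g_0,\dots,g_{T-1}$ and all $z\in Q$,
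$$\sum_t\langle g_t,p_t-z\rangle\le\eta\sum_t\mathbb E_aN_{a,t}+\frac{n\Gamma_0}{\eta}.$$

The learner follows the regularized leader, with a regularizer that changes over time.

### 3.1 The regularizers

Fix $\sigma>0$ and a *grid*, that is, a partition of $\mathbb R$ into half-open intervals of length $\sigma$. Elements $u,v$ *agree at time $s$* if $p_s(u)$ and $p_s(v)$ lie in the same interval. Let
$$\varphi(x)=\begin{cases}x^2/(2\sigma),&|x|\le4\sigma,\\4|x|-8\sigma,&|x|>4\sigma,\end{cases}\qquad\psi(x)=\min\{x^2/(2\sigma),\,8\sigma\}.$$
We need three elementary facts.

- **(H1)** Both $\chi=\varphi$ and $\chi=\psi$ satisfy $\chi(x+y)\le2\chi(x)+2\chi(y)$.
- **(H2)** If $|x_0|\le2\sigma$, then $\varphi(x)-\varphi(x_0)-\varphi'(x_0)(x-x_0)\ge\frac12\varphi(x-x_0)$.
- **(H3)** The tangent to $\varphi$ at $x_0$, evaluated at $x$, lies between $-2\varphi(x)-\frac32\psi(x_0)$ and $2\varphi(x)-\frac12\psi(x_0)$.

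Fact (H1) is immediate for $\psi$. For $\varphi$ it follows from convexity and $\varphi(2x)\le4\varphi(x)$. For (H2), integrate $|\varphi'(x_0+y)-\varphi'(x_0)|\ge\min(|y|/\sigma,2)\ge\frac12|\varphi'(y)|$. For (H3), the tangent equals $\varphi'(x_0)x-\psi(x_0)$. It lies below $\varphi$ at $\pm2x$, so $|\varphi'(x_0)x|\le2\varphi(x)+\frac12\psi(x_0)$.

For a nonempty $C\subseteq E$ and a partition $\Pi$, put
$$V_C(p)=\frac1{|C|}\sum_{u,v\in C}\varphi(p(u,v)),\qquad V_\Pi=\sum_{C\in\Pi}V_C,$$
where the first sum is over ordered pairs. Let $\operatorname{Tan}_tF$ be the affine function tangent to $F$ at $p_t$. Let $A=144(1+\lceil\log_2n\rceil)$.

**Lemma 8.** Let $j\ge0$, let $p_a,p_{a+1},\dots$ be any sequence, and suppose all elements of $C$ agree at time $a$. There are differentiable convex functions $\Psi_t$ for $a\le t\le a+K^j$, and partitions $\Pi_t$ of $C$ for $a\le t<a+K^j$, with the following properties.

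1. $\Psi_a=0$, each $\Psi_t$ is determined by $p_a,\dots,p_{t-1}$, and $\Psi_t(p)\le A^jV_C(p-p_a)$.
2. $\Psi_{t+1}(p)\ge\operatorname{Tan}_t\Psi_t(p)+V_{\Pi_t}(p-p_t)$.
3. Elements of $C$ that agree at all times in $S_j(a,t)$ lie in the same part of $\Pi_t$.

*Proof.* For $j=0$, take $\Psi_{a+1}(p)=V_C(p-p_a)$ and $\Pi_a=\{C\}$.

For $j\ge1$, let $a_i=a+iK^{j-1}$. For $0\le i<K$, let $\mathcal P_i$ be the partition of $C$ by agreement at all of $a_0,\dots,a_i$. We first construct convex functions $F_i$, determined by $p_{a_0},\dots,p_{a_i}$, such that (with $F_{-1}=0$)

- (a) $F_i(p)\le A\,V_C(p-p_a)$;
- (b) $\operatorname{Tan}_{a_i}F_i=\operatorname{Tan}_{a_i}F_{i-1}$;
- (c) $F_i(p)\ge\operatorname{Tan}_{a_i}F_i(p)+V_{\mathcal P_i}(p-p_{a_i})$.

*Construction of $F_i$.* For $D\subseteq C$, define
$$W_D(p)=V_D(p-p_a),\qquad U_D(p)=\frac1{|C|}\sum_{u\in D,\ w\in C}\varphi\big((p-p_a)(u,w)\big).$$
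The function $U_D$ is additive in $D$, and $U_C=W_C$. Applying (H1) through an intermediate element $w$, and averaging over $w\in C$, gives $W_D\le4U_D$. Likewise $W_D^\psi\le4U_D^\psi$, where the superscript means that $\psi$ replaces $\varphi$. By (H3), for any time $s$,
$$W_D+\operatorname{Tan}_s(12U_D-W_D)\le3W_D+24U_D+\tfrac32W_D^\psi(p_s)-6U_D^\psi(p_s)\le36U_D.\tag{2}$$

For $0\le l\le\lceil\log_2n\rceil$, say that a part $D\in\mathcal P_h$ is *$l$-born at step $h$* if $|D|\le2^l$, and either $h=0$ or the part of $\mathcal P_{h-1}$ containing $D$ has more than $2^l$ elements. For fixed $l$, the $l$-born sets are disjoint. Let $R_{l,i}$ be the set of elements of $C$ that lie in no set $l$-born by step $i$. Define
$$F_i=4\sum_l\Big[12U_{R_{l,i}}+\sum_{h\le i}\ \sum_{D\ l\text{-born at step }h}\big(W_D+\operatorname{Tan}_{a_h}(12U_D-W_D)\big)\Big].$$

By (2), each bracket is at most $36W_C$, which gives (a).

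Passing from $F_{i-1}$ to $F_i$ replaces some terms $12U_D$ by functions with the same tangent at $p_{a_i}$. For $i=0$, all tangents at $p_a$ vanish. This gives (b).

For (c), note that $F_i$ is an affine function plus a nonnegative combination of the terms $\varphi((p-p_a)(u,v))$. Let $D'\in\mathcal P_i$ and $l=\lceil\log_2|D'|\rceil$. Then $D'$ lies in a set $D$ that is $l$-born by step $i$, and $|D|\le2|D'|$. So the term of each ordered pair $u,v\in D'$ has coefficient at least $2/|D'|$. Such a pair agrees at times $a$ and $a_i$, so $|(p_{a_i}-p_a)(u,v)|\le2\sigma$. Now (H2) gives (c).

*Construction of $\Psi_t$.* Apply the induction hypothesis to each $D\in\mathcal P_i$ on the interval $[a_i,a_{i+1}]$, obtaining $\Psi_t^D$ and $\Pi_t^D$. On this interval put
$$\Pi_t=\bigcup_{D\in\mathcal P_i}\Pi_t^D,\qquad\Theta_t=A^{j-1}\operatorname{Tan}_{a_i}F_i+\sum_{D\in\mathcal P_i}\Psi_t^D .$$
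The functions $\Theta_t$ satisfy the inequality in property 2. By induction and (c), they also satisfy $\Theta_t\le A^{j-1}F_i$.

Set $\Psi_t=\Theta_t$ for $a_i<t<a_{i+1}$, and $\Psi_{a_{i+1}}=A^{j-1}F_i$. Property 1 follows from (a). By (b), $\Psi_{a_i}$ and $\Theta_{a_i}$ have the same tangent at $p_{a_i}$. Since also $\Psi_{a_{i+1}}\ge\Theta_{a_{i+1}}$, property 2 holds throughout the interval. Property 3 holds because $S_j(a,t)$ contains $\{a_0,\dots,a_i\}\cup S_{j-1}(a_i,t)$. ∎

### 3.2 Proof of Proposition 7

Let $\sigma$ range over the powers of two in $[1/T,\,8(m+1)/\eta]$. For each $\sigma$, take the $m+1$ grids with endpoint sets $\frac{i\sigma}{m+1}+\sigma\mathbb Z$, for $0\le i\le m$. Call this family of grids $\Omega$. It has size $O(m\log n)$.

For each $\omega\in\Omega$ and $a\in\{-T,\dots,-1\}$, apply Lemma 8 with $j=L$ and $C=E$, obtaining $\Psi_t^{a,\omega}$ and $\Pi_t^{a,\omega}$. Write $\varphi_\omega$ and $V^\omega$ for the corresponding $\varphi$ and $V$. With $B=16(m+1)/\eta$, put
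$$\Psi_t=2B\,\mathbb E_a\sum_\omega\Psi_t^{a,\omega},\qquad\mathcal V_t=2B\,\mathbb E_a\sum_\omega V^\omega_{\Pi_t^{a,\omega}},\qquad\Phi_t(p)=\Psi_t(p)+\sum_{0\le s<t}\langle g_s,p\rangle .$$
For $0\le t\le T$, the learner picks $p_t\in Q$ such that
$$\langle\nabla\Phi_t(p_t),\,p-p_t\rangle\ge-1/T\quad\text{for all }p\in Q.\tag{3}$$
The function $\Phi_t$ is known at that time. It is an affine function plus polynomially many terms $\varphi_\omega(p(u,v)-\text{const})$, with polynomially bounded nonnegative coefficients. It is therefore convex with polynomially bounded smoothness. Projected gradient descent finds a point satisfying (3), with $O(\log n)$ bits per coordinate, in polynomial time.

We have $\Psi_t^{a,\omega}\ge0$ for $t\le0$. Indeed, suppose this holds for some $t<0$. Property 1 shows that the function attains its minimum value $0$ at $p_t=0$. Its tangent there vanishes, so property 2 gives the claim for $t+1$. Hence $\Phi_0(p_0)\ge0$.

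Let $\Delta_t=p_{t+1}-p_t$. Property 2 and (3) give
$$\Phi_{t+1}(p_{t+1})\ge\Phi_t(p_t)+\langle g_t,p_{t+1}\rangle+\mathcal V_t(\Delta_t)-1/T .$$
Also $\Phi_T(p_T)\le\Phi_T(z)+1/T$. Summing over $t$,
$$\sum_t\langle g_t,p_t-z\rangle\le\Psi_T(z)+2+\sum_t\big(-\langle g_t,\Delta_t\rangle-\mathcal V_t(\Delta_t)\big).\tag{4}$$
By property 1 and $\varphi(x)\le4|x|$, we have $\Psi_T(z)\le16B|\Omega|A^Ln$.

To bound the last sum in (4), fix $a$ and $t$, and write $\Delta=\Delta_t$ and $d=d_{a,t}$. Let $C_\omega(u)$ be the part of $\Pi_t^{a,\omega}$ containing $u$, and put
$$e(u)=\frac1T+B\sum_\omega\frac1{|C_\omega(u)|}\sum_{w\in C_\omega(u)}\varphi_\omega(\Delta(u,w)).$$
We claim that
$$|\Delta(u,v)|\le\eta\,d(u,v)+e(u)+e(v)\quad\text{for all }u,v.\tag{5}$$

Let $\delta=|\Delta(u,v)|\le4$. We may assume $\delta>1/T$ and $\delta>\eta\,d(u,v)$. Choose $\sigma$ with $(m+1)\delta/\eta\le\sigma<2(m+1)\delta/\eta$. Then $d(u,v)<\sigma/(m+1)$, so each checkpoint separates $u$ from $v$ in at most one of the $m+1$ grids of this scale.

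There are at most $m$ checkpoints. By property 3, some grid $\omega$ of this scale therefore has $C_\omega(u)=C_\omega(v)$. Every $w$ in this part has $|\Delta(u,w)|\ge\delta/2$ or $|\Delta(v,w)|\ge\delta/2$. Hence
$$e(u)+e(v)\ge B\varphi_\omega(\delta/2)=B\delta^2/(8\sigma)\ge\delta,$$
which proves (5).

Define $f(u)=\min_v[\Delta(v)+e(v)+\eta\,d(u,v)]$. Then $|f(u,v)|\le\eta\,d(u,v)$, and (5) gives $|f(u)-\Delta(u)|\le e(u)$. So
$$-\langle g_t,\Delta\rangle\le\eta N_{a,t}+2\sum_ue(u).$$
Averaging over $a$ gives $-\langle g_t,\Delta_t\rangle\le\eta\,\mathbb E_aN_{a,t}+2n/T+\mathcal V_t(\Delta_t)$. Substituting this in (4) proves the proposition. ∎

## 4. The fractional problem

A function $H$ on $\mathbb R^E$ is *submodular* if $H(p\vee q)+H(p\wedge q)\le H(p)+H(q)$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum.

The next lemma says that if $H$ is low at a few points, then it is low at every Lipschitz perturbation of their mean. It is in the spirit of Razborov's bound on submodular complexity measures [13]. The proof uses the interpolation argument for the Sudakov–Fernique inequality [14].

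**Lemma 9.** Let $H:\mathbb R^E\to[0,\infty)$ be convex, submodular, 2-Lipschitz in $\ell_1$, and invariant under adding constant vectors. Let $z_1,\dots,z_k\in Q$ have mean $\mu$, where $k\le2m$. Suppose $|f(u,v)|\le\max_i|(z_i-\mu)(u,v)|$ for all $u,v$. Then
$$H(\mu+f/\Lambda)\le2\sum_iH(z_i)+n^{-2},$$
where $\Lambda=O(m\sqrt{\log n})$ depends only on $n$.

*Proof.* Let $\tau=\sqrt{8\ln n}$, $\kappa=1/(4m\tau)$ and $\Lambda=\sqrt{\pi/2}/\kappa$. Take independent standard Gaussians $Z_0,\dots,Z_k$, and put
$$\xi=\kappa Z_0f,\qquad\zeta=\kappa\sum_{i=1}^kZ_i(z_i-\mu).$$
By hypothesis, $\mathbb E\,\xi(u,v)^2\le\mathbb E\,\zeta(u,v)^2$ for all $u,v$.

We first show that $\mathbb EH(\mu+\xi)\le\mathbb EH(\mu+\zeta)$. By convolving with a smooth bump and taking a limit, we may assume that $H$ is smooth with bounded second derivatives. Submodularity gives $\partial_{uv}H\le0$ for $u\ne v$. Invariance gives $\sum_v\partial_{uv}H=0$. With $Y_s=\mu+\sqrt s\,\zeta+\sqrt{1-s}\,\xi$, Gaussian integration by parts therefore yields
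$$\frac d{ds}\mathbb EH(Y_s)=\frac12\sum_{\{u,v\}}\mathbb E[-\partial_{uv}H(Y_s)]\,\big(\mathbb E\,\zeta(u,v)^2-\mathbb E\,\xi(u,v)^2\big)\ge0 .$$

Next, clip $Z_1,\dots,Z_k$ to $[-\tau,\tau]$, obtaining $\zeta'$ from $\zeta$. Since $\kappa\tau\le1/(2k)$, the point $\mu+\zeta'$ is a convex combination of the $z_i$. Also $\mathbb E\|\zeta-\zeta'\|_1\le2nk\kappa e^{-\tau^2/2}\le n^{-3}$. Hence $\mathbb EH(\mu+\zeta)\le\sum_iH(z_i)+2n^{-3}$.

Finally, $\mathbb E[\xi\mid Z_0>0]=f/\Lambda$. Jensen's inequality and $H\ge0$ give $H(\mu+f/\Lambda)\le2\,\mathbb EH(\mu+\xi)$. ∎

Now consider any two matroids of equal rank on $E$. Let $\rho_i(c)$ be the maximum $c$-weight of a base of the $i$-th matroid. A *$T$-pair* is a pair $(x,y)$, where $x$ is the average of a list of $T$ base indicator vectors of the first matroid, and $y$ is such an average for the second. Put
$$\operatorname{gap}(c_1,c_2;x,y)=\rho_1(c_1)-\langle c_1,x\rangle+\rho_2(c_2)-\langle c_2,y\rangle .$$

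**Proposition 10.** There is a small $\Gamma$ such that the following holds with $\gamma=n\Gamma/T$. Let $c_1,c_2\in\mathbb Q^E$, let $\beta\in Q$ be rational with coordinate sum zero, and put
$$h(p)=\rho_1(c_1+p)+\rho_2(c_2-p)-\langle\beta,p\rangle .$$
A deterministic polynomial-time algorithm computes $2T$ maximum-weight bases and outputs $q\in Q$ and a $T$-pair $(x,y)$. If $h(0)\le\inf h+\gamma$, then
$$\|x-y-\beta\|_1\le2\gamma\qquad\text{and}\qquad\operatorname{gap}(c_1+q,c_2-q;x,y)\le\gamma/2 .$$

*Proof.* **The algorithm.** Let $\alpha=1/16$, $\nu=\sum_{d=1}^{2T}1/d$, and $\lambda_d=1/(\nu d)$ for $1\le d\le2T$. Set $q_s=\bar q_s=0$ for $s<0$. Run the learner of Proposition 7, with $\eta$ chosen below. In round $t$, put
$$\bar q_t=\sum_d\lambda_dq_{t-d},\qquad q_t=(1-\alpha)p_t+\alpha\bar q_t .$$
Let $x_t$ and $y_t$ be the indicator vectors of maximum-weight bases for $c_1+q_t$ and $c_2-q_t$ in the two matroids. Give the learner $g_t=x_t-y_t-\beta$. Output the averages $q,x,y$ of $q_t,x_t,y_t$ over the $T$ rounds.

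**Setup.** Assume $h(0)\le\inf h+\gamma$, and let $H=h-\inf h$. The greedy algorithm gives
$$\rho_i(c)=\int_{\mathbb R}\big(\operatorname{rk}_i\{e:c(e)\ge\theta\}-\operatorname{rk}_i(E)\,\mathbf 1_{\theta\le0}\big)\,d\theta,$$
so $\rho_i$ is submodular. Negating the argument preserves submodularity. Since the ranks are equal and $\beta$ sums to zero, $H$ satisfies the hypotheses of Lemma 9.

Let $\ell_t(p)=H(q_t)+\langle g_t,p-q_t\rangle$. Then $\ell_t\le H$, because $g_t$ is a subgradient of $H$ at $q_t$. Define the nonnegative averages
$$\mathsf H_0=\frac1T\sum_tH(q_t),\quad\mathsf H_1=\frac1T\sum_{t,d}\lambda_dH(q_{t-d}),\quad\mathsf S=\frac1T\sum_{t,d}\lambda_d(H-\ell_t)(q_{t-d}).$$
Since $H(0)\le\gamma$, we have $\mathsf H_1\le\mathsf H_0+\gamma$. Since $\ell_t$ is affine, the definition of $q_t$ gives
$$\frac{1-\alpha}T\sum_t\ell_t(p_t)=\mathsf H_0-\alpha\mathsf H_1+\alpha\mathsf S.\tag{6}$$

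**The transport cost.** We show that, for a small integer $P$,
$$\frac1T\sum_t\mathbb E_aN_{a,t}\le P\,(\mathsf H_0+\mathsf H_1+\mathsf S+n^{-2}).\tag{7}$$
Fix $a$ and $t$. Let $\mathcal L$ be the list of the points $q_s$ and $\bar q_s$ for $s\in S_L(a,t)$, and let $\mu$ be its mean. By (1), $\mathcal L$ has at most $2m$ entries and contains $q_a=0$. As $p_s=(q_s-\alpha\bar q_s)/(1-\alpha)$, it follows that
$$d_{a,t}(u,v)\le3\max_{z\in\mathcal L}|(z-\mu)(u,v)| .$$

Let $f$ attain the maximum defining $N_{a,t}$. Let $J=H+(H-\ell_t)$, which is convex and nonnegative. We have $-\ell_t(\mu)\le\sum_{z\in\mathcal L}(H-\ell_t)(z)$. Using $\ell_t\le H$ and applying Lemma 9 to $f/3$, we get
$$\frac{N_{a,t}}{3\Lambda}=\ell_t\Big(\mu+\frac f{3\Lambda}\Big)-\ell_t(\mu)\le2\sum_{z\in\mathcal L}J(z)+n^{-2}.$$

Write $j_d=J(q_{t-d})$ and $\bar j=\sum_d\lambda_dj_d$. By (1) and the convexity of $J$,
$$\mathbb E_a\sum_{z\in\mathcal L}J(z)\le j_0+\bar j+\sum_{d=1}^{2T}\frac{2K}d\Big(j_d+\sum_{e=1}^{2T}\lambda_ej_{d+e}\Big).$$
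The identity $\frac1{de}=\frac1{d+e}\big(\frac1d+\frac1e\big)$ gives $\sum_{d+e=b}\lambda_e/d\le2/b$. Also $j_b=J(0)$ for all $b\ge T$, so $\sum_{b=1}^{4T}j_b/b\le3\nu\bar j$. The right side above is therefore at most $15K\nu(j_0+\bar j)$.

The average of $j_0+\bar j$ over $t$ is $\mathsf H_0+\mathsf H_1+\mathsf S$. This proves (7) with $P=\lceil90\Lambda K\nu\rceil$.

**Conclusion.** Take $\eta=\alpha/P$, and let $\bar\ell=\frac1T\sum_t\ell_t$. Choose a small $\Gamma$ large enough that $\alpha n^{-2}+n\Gamma_0/(\eta T)\le\alpha\gamma$. Proposition 7 and (7) give, for every $z\in Q$,
$$\frac1T\sum_t\ell_t(p_t)-\bar\ell(z)\le\alpha(\mathsf H_0+\mathsf H_1+\mathsf S+\gamma).$$
The right side is nonnegative, so we may multiply the left side by $1-\alpha$. When we then substitute (6), the term $\mathsf S$ cancels. Using $\mathsf H_1\le\mathsf H_0+\gamma$, we obtain
$$15\,\bar\ell(z)\ge13\,\mathsf H_0-3\gamma\qquad\text{for all }z\in Q.$$
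Since $\bar\ell(0)\le H(0)\le\gamma$, this gives $\mathsf H_0\le2\gamma$ and
$$\|x-y-\beta\|_1=\bar\ell(0)-\min_{z\in Q}\bar\ell(z)\le2\gamma .$$
Finally, the gap of the output equals $H(q)-\bar\ell(q)$. By convexity $H(q)\le\mathsf H_0$, so the gap is at most $(2\mathsf H_0+3\gamma)/15\le\gamma/2$. ∎

## 5. Rounding

By cost scaling, we can make a $T$-pair almost exactly optimal for given weights, while increasing $\|x-y\|_1$ only slightly.

**Lemma 11.** Let $(x^0,y^0)$ be a $T$-pair, and let $w$ be a vector of nonnegative integers of size $n^{O(1)}$. With $O(T\log n)$ maximum-weight base computations we can find a splitting $c_1+c_2=w$ and a $T$-pair $(x,y)$ with
$$\operatorname{gap}(c_1,c_2;x,y)\le n^{-5},\qquad\|x-y\|_1\le\|x^0-y^0\|_1+O(\gamma\log n).$$

*Proof.* Start with $(x^0,y^0)$ and $(c_1,c_2)=(w,0)$. The gap is at most $n\|w\|_\infty$.

Suppose the current gap is at most $G$. Multiply $c_1$ and $c_2$ by $\gamma/G$, and set $\beta=x-y$. Then $h(p)\ge\langle c_1,x\rangle+\langle c_2,y\rangle$ for every $p$, so $h(0)\le\inf h+\gamma$. Apply Proposition 10 and undo the scaling. This gives a splitting of $w$ and a $T$-pair with gap at most $G/2$, and $\|x-y\|_1$ grows by at most $2\gamma$. Repeat $O(\log n)$ times. ∎

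We choose the weights by the girth-doubling method of Fenner, Gurjar and Thierauf [15], which Gurjar and Thierauf adapted to matroid intersection [16].

**Lemma 12.** Let $(x^0,y^0)$ be a $T$-pair for matroids $M_1,M_2$ of equal rank. With $O(T\log^2n)$ greedy calls we can find bases $X$ of $M_1$ and $Y$ of $M_2$ such that
$$|X\triangle Y|\le\|x^0-y^0\|_1+O(\gamma\log^2n).$$

*Proof.* For an ordered partition $\mathcal P=(P_1,P_2,\dots)$ of $E$, let
$$M[\mathcal P]=\bigoplus_j\,(M|P_{\le j})/P_{<j}.$$
Its bases are the bases $X$ of $M$ with $|X\cap P_{\le j}|=\operatorname{rk}(P_{\le j})$ for all $j$. A maximum-weight base of $M[\mathcal P]$ costs one greedy call to $M$: sort first by part and then by decreasing weight. For weights $c$, a base $X$ of $M[\mathcal P]$ falls short of the maximum weight by
$$\sum_j\int_{\mathbb R}\big(\operatorname{rk}(P_{j,\theta})-|X\cap P_{j,\theta}|\big)\,d\theta,\qquad P_{j,\theta}=P_{<j}\cup\{e\in P_j:c(e)\ge\theta\}.\tag{8}$$

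We maintain ordered partitions $\mathcal P_1,\mathcal P_2$, initially trivial, and a $T$-pair for $M_1[\mathcal P_1]$ and $M_2[\mathcal P_2]$. Let $\mathcal G$ be the bipartite multigraph whose nodes are the parts of $\mathcal P_1$ and of $\mathcal P_2$. Each $e\in E$ is an edge joining the two parts that contain it.

*Doubling the girth.* Suppose $\mathcal G$ has girth at least $g$, where $g$ is even. Initially $g=2$. Any two nodes are joined by at most one path with fewer than $g/2$ edges. A cycle of length less than $2g$ splits into at most four paths of at most $g/2$ edges each, so it is determined by the first directed edges of these paths. Hence there are $O(n^4)$ such cycles, and we can list them.

Choose nonnegative integers $w(e)=O(n^4)$ so that the alternating sum of $w$ around each listed cycle is nonzero. This can be done one edge at a time, since each cycle forbids at most one value for its last edge.

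Apply Lemma 11 to $M_1[\mathcal P_1]$ and $M_2[\mathcal P_2]$ with these weights. Since $T\le n^2$, each base in the new lists is within $n^{-3}$ of maximum weight for its vector $c_i$. Refine $\mathcal P_i$ by sorting each part by decreasing $c_i$ and cutting wherever consecutive values differ by more than $n^{-3}$.

The integrand in (8) is a nonnegative integer, so it vanishes at each new cut, for every base in the list. Thus we have a $T$-pair for the refined partitions. Moreover, $c_i$ varies by at most $n^{-2}$ on each new part of $\mathcal P_i$.

Consider a cycle of the new graph. Its consecutive edges share, alternately, a part of $\mathcal P_1$ and a part of $\mathcal P_2$. The alternating sum of $w=c_1+c_2$ around it therefore has absolute value at most $1/n$. Being an integer, this sum is zero.

The same edges form a closed trail in the old graph. If its length were less than $2g$, the trail would be a single cycle, contradicting the choice of $w$. So the new graph has girth at least $2g$.

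After $\lceil\log_2n\rceil$ such steps, $\mathcal G$ is a forest. The final pair $(x,y)$ satisfies $\|x-y\|_1\le\|x^0-y^0\|_1+O(\gamma\log^2n)$.

*Rounding on the forest.* At each node of $\mathcal G$, choose one of the $T$ listed bases of the corresponding matroid and restrict it to that part. Since $M_i[\mathcal P_i]$ is a direct sum, any such choices combine into bases $X$ and $Y$.

Root each tree of $\mathcal G$, and choose uniformly at each root. Suppose a child is joined to its parent by the edge $e$, and the parent's choice is uniformly distributed. Draw the child's indicator of $e$ from the parent's indicator, using the maximal coupling of Bernoulli variables with means $x(e)$ and $y(e)$. Then choose uniformly among the child's listed bases with that value of the indicator.

The child's choice is again uniformly distributed, and the two indicators differ with probability $|x(e)-y(e)|$. Hence $\mathbb E|X\triangle Y|=\|x-y\|_1$. Dynamic programming on the forest finds choices minimizing $|X\triangle Y|$, deterministically and without further queries. ∎

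**Proof of Theorem 3.** For $k\le\min_i\operatorname{rk}(M_i)$, truncate both matroids to rank $k$. A greedy base of a truncation consists of the first $k$ elements of the original greedy base. Run Proposition 10 on the truncations with $c_1=c_2=\beta=0$, and *accept* $k$ if the output satisfies $\|x-y\|_1\le2\gamma$. Values above the smaller rank are not accepted.

If $k\le r$, the truncations have a common base. Then $h\ge0=h(0)$, so $k$ is accepted. Binary search finds an accepted $k$ such that $k+1$ is not accepted, and this $k$ is at least $r$.

Apply Lemma 12 to the pair found for this $k$. The set $X\cap Y$ is a common independent set, and
$$|X\cap Y|=k-\tfrac12|X\triangle Y|\ge r-O\!\left(\frac{n\Gamma\log^2n}{T}\right).$$
Choosing $T=\Theta(\varepsilon^{-1}\Gamma\log^2n)\le n^2$ makes the error at most $\varepsilon n$. The total number of greedy calls is $O(T\log^2n)$, and all other steps take polynomial time. ∎

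This completes the proof of Theorem 1.
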